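\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\M}{\mathrm M}
\DeclareMathOperator{\dist}{dist}

\title[Optimal Bounds for Marcinkiewicz Type Multipliers]{Optimal Sparse and Weighted Bounds for Walsh and Fourier Multipliers of Marcinkiewicz Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all exponents for which multipliers of bounded $q$-variation on dyadic blocks have a sparse bound, including those on the critical line. We also find the sharp power of the $A_p$ characteristic for Marcinkiewicz multipliers and Littlewood-Paley square functions, for every $1<p<\infty$. For multipliers on $L^2(w)$ the power is $2$. This disproves two conjectures of Lerner. These results hold in both the Walsh and the Fourier settings.
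\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We determine the range of sparse bounds for multipliers of bounded $q$-variation, and the growth of the weighted norms of Marcinkiewicz multipliers. Our starting points are an article of Lerner \cite{Ler} and the sparse bounds of Chen, Culiuc, Di Plinio, Lacey and Ou \cite{CCDLO} for the Walsh model.

Two settings are treated side by side. In the \emph{Fourier setting}, $T_m$ is the Fourier multiplier on $\mathbb R$ with symbol $m$, and the \emph{blocks} are the intervals $\pm[2^k,2^{k+1})$, $k\in\mathbb Z$. In the \emph{Walsh setting}, $T_m$ multiplies the Walsh coefficients of a function on $[0,1)$ by $m:\mathbb N\to\mathbb C$. The blocks are then $\{0\}$ and $[2^k,2^{k+1})$, $k\ge0$, and spatial intervals are dyadic. We write $T_\alpha=T_{\one_\alpha}$. Following Coifman, Rubio de Francia and Semmes \cite{CRS}, set
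\[
\|m\|_{V_q}=\|m\|_\infty+\sup_{B\text{ block}}\ \sup_{\xi_0<\dots<\xi_n\text{ in }B}\Big(\sum_j|m(\xi_j)-m(\xi_{j-1})|^q\Big)^{1/q}.
\]
Thus $V_1$ is the Marcinkiewicz class. For an integer $\lambda\ge2$, let
\[
(S_\lambda f)^2=\sum_k|T_{\{\lambda^{k-1}\le|\xi|<\lambda^k\}}f|^2,\qquad P_\lambda=\sum_kT_{[\lambda^{2k-1},\lambda^{2k})}.
\]
In the Fourier setting $k\in\mathbb Z$. In the Walsh setting $k\ge1$, and $|\widehat f(0)|^2$ is added to the first sum. The operator $P_\lambda$ is a Marcinkiewicz multiplier.

Let $\la f\ra_{I,X}$ be the Luxemburg norm of $f$ in the Orlicz space $X$, relative to $dx/|I|$ on the interval $I$. For $X=L^p$ and $X=L^1$ we write $\la f\ra_{I,p}$ and $\la f\ra_I$. We use the scale
\[
X_1=L(\log L)^{1/2},\quad \kappa_1=1;\qquad X_p=L^p,\quad \kappa_p=(p-1)^{-1/2}\quad(p>1).
\]
A collection $\mathcal S$ of intervals is \emph{sparse} if its members $I$ contain pairwise disjoint subsets of measure at least $|I|/10$.

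\begin{definition}
The sparse norm $\|T\|_{X,Y}$ is the least $C$ such that
\[
|\la Tf,g\ra|\le C\sup_{\mathcal S\text{ sparse}}\sum_{I\in\mathcal S}|I|\la f\ra_{I,X}\la g\ra_{I,Y}
\]
for all bounded, compactly supported $f,g$.
\end{definition}

\begin{definition}
An \emph{$R_q$-atom} is a symbol $\sum_\alpha c_\alpha\one_\alpha$, where the $\alpha$ are disjoint intervals, each inside a block, and $\sum_{\alpha\subset B}|c_\alpha|^q\le1$ for every block $B$. The atomic space they generate is $R_q$. The space $R_{q,1}$ is generated by those atoms which, for some $J$, have at most $J$ intervals in each block and all $c_\alpha=J^{-1/q}$.
\end{definition}

One has $R_{q,1}\subset R_q\subset V_q\subset R_{\tilde q,1}$ for $\tilde q>q$. The multiplier estimate in the main theorem of \cite{CCDLO} is the Walsh inequality
\begin{equation}\label{e:old}
\|T_m\|_{X_1,L^q}\lesssim\kappa_q\|m\|_{R_{q,1}},\qquad 1<q\le2 .
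\end{equation}
That paper also gives a Marcinkiewicz multiplier with $\|T_m\|_{L^q,L^q}\gtrsim\kappa_q^2$. In the Fourier setting, Bakas, Ciccone, Di Plinio, Fraccaroli, Parissis and Vitturi \cite{BCD} proved the $(X_1,X_1)$ bound for $V_1$, the $(X_1,L^1)$ bound for the square function, and sparse bounds for $R_{q,1}$, $q\le2$. They allow much more general singular sets. For $q>1$, results on $R_{q,1}$ reach $V_q$ only at the cost of increasing $q$. See \cite{BRS} for endpoint sparse bounds for other multiplier classes.

Our main theorem is a complete answer for $V_q$. We assume $1/p_1+1/p_2>1$, since otherwise the supremum of the sparse forms on $\mathbb R$ is infinite.

\begin{theorem}\label{t:main}
Let $1\le q,p_1,p_2<\infty$ with $1/p_1+1/p_2>1$. In either setting, $\|T_m\|_{X_{p_1},X_{p_2}}<\infty$ for every $m\in V_q$ if and only if
\begin{equation}\label{e:region}
\frac1{p_1}+\frac1{p_2}\le1+\frac1q\qquad\text{and}\qquad\max\Big\{\frac1{p_1},\frac1{p_2}\Big\}<\frac12+\frac1q .
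\end{equation}
In that case $\|T_m\|_{X_{p_1},X_{p_2}}\lesssim\|m\|_{V_q}$.
\end{theorem}

For $q<2$ the second condition is void. So the $(X_1,L^q)$ bound extends from $R_{q,1}$ to all of $V_q$, and it is one end of a segment of critical bounds. For $q\ge2$ the critical segment survives, but its two ends do not. The example behind this also shows that the local $L(\log L)^{1/2}\to L^{1,\infty}$ theorem of Tao and Wright \cite{TW} for $R_2$ does not extend to $V_2$; see Remark~\ref{r:TW}. A related failure of strong type bounds for $V_q$, at the boundary of the admissible range, was found by Kr\'ol \cite{Krol}.

The next theorem recovers the ends of the segment for $R_q$, with sharp constants, and contains \eqref{e:old}. We prove it in the Walsh setting only. Its second part concerns the inequality
\begin{equation}\label{e:r}
\la (Sf)^r,g\ra\lesssim\sup_{\mathcal S}\sum_{I\in\mathcal S}|I|\la f\ra_{I,X_1}^r\la g\ra_I,\qquad g\ge0 .
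\end{equation}

\begin{theorem}\label{t:walsh}
In the Walsh setting the following hold.
\begin{enumerate}
\item If $1\le q<\infty$, $1\le p_1,p_2\le2$ and $1/p_1+1/p_2=1+1/q$, then
\[
\|T_m\|_{X_{p_1},X_{p_2}}\lesssim\kappa_{p_1}\kappa_{p_2}\|m\|_{R_q}
\]
with an absolute constant. The reverse inequality holds for one fixed symbol, which is an $R_q$-atom for every $q$.
\item Inequality \eqref{e:r} holds for $S=S_\lambda$ and $r=1$. If $\lambda$ is not a power of $2$, it fails for every $r>1$, both for $S=S_\lambda$ and for $S=S_2\circ P_\lambda$.
\end{enumerate}
\end{theorem}

The main theorem of \cite{CCDLO} asserts \eqref{e:r} for these operators and $1\le r\le2$. By part (2), that assertion has to be restricted to $r=1$. The case $r=1$ is theirs, and we reprove it because we use it.

\bigskip

We turn to weights. Let $[w]_{A_p}=\sup_I\la w\ra_I\la w^{1-p'}\ra_I^{p-1}$, and
\[
\alpha_p=\frac1{2(p-1)}+\max\Big\{1,\frac1{p-1}\Big\},\qquad\beta_p=\alpha_p+\frac12 .
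\]
In the Fourier setting, Lerner \cite[Theorems 1.1 and 1.2]{Ler} proved
\begin{equation}\label{e:lerner}
\|S_2\|_{L^p(w)\to L^p(w)}\lesssim[w]_{A_p}^{\alpha_p},\qquad\|T_m\|_{L^p(w)\to L^p(w)}\lesssim\|m\|_{V_1}[w]_{A_p}^{\beta_p}.
\end{equation}
(His symbols are differentiable inside each block, and the general case follows by approximation.) He obtained the exponents below as lower bounds, and conjectured that they are the truth.

\begin{conjecture}[{\cite[Conjectures 5.1 and 5.2]{Ler}}]\label{j:lerner}
The best exponents in \eqref{e:lerner} are $\max\{1,\frac3{2(p-1)}\}$ and $\frac32\max\{1,\frac1{p-1}\}$, respectively.
\end{conjecture}

The first of these equals $\alpha_p$ for $p\le2$. We show that the conjecture fails in every other case.

\begin{theorem}\label{t:weight}
Let $\lambda=2$ in the Fourier setting, and let $\lambda$ not be a power of $2$ in the Walsh setting. For $1<p<\infty$ and $t\ge1$,
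\[
\sup_{[w]_{A_p}\le t}\|S_\lambda\|_{L^p(w)\to L^p(w)}\simeq t^{\alpha_p},\qquad
\sup_{[w]_{A_p}\le t}\ \sup_{\|m\|_{V_1}\le1}\|T_m\|_{L^p(w)\to L^p(w)}\simeq t^{\beta_p}.
\]
The second lower bound holds for the single operator $P_\lambda$.
\end{theorem}

In particular, the sharp $A_2$ exponent for Marcinkiewicz multipliers is $2$. The Walsh form of Conjecture~\ref{j:lerner} is stated in \cite{CCDLO} as a consequence of \eqref{e:r} with $r=3/2$, for the square function and, when $\max\{p,p'\}\ge5/2$, for multipliers. The range $5/3<p<5/2$ is left open there. Theorem~\ref{t:weight} settles that range and corrects those statements.

The sparse bounds rest on a multi-frequency Calder\'on-Zygmund decomposition, as in \cite{NOT,CCDLO,BCD}. The new step, in \S\ref{s:core}, is to leave the symbol whole and to sort the wave packets of $f$ and $g$ by the oscillation of the symbol on their spectra. The recursion is carried out in \S\ref{s:mult} and \S\ref{s:square}. Theorem~\ref{t:weight} is proved in \S\ref{s:weight}, and the lower bounds on sparse forms in \S\ref{s:lower}. Implied constants may depend on the exponents and on $\lambda$, unless they are called absolute. The Hardy-Littlewood maximal operator is $\M$, and $\M_rf=(\M|f|^r)^{1/r}$.

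\section{Walsh Analysis}

\subsection{Tiles}
For $n=\sum_{i\ge0}n_i2^i$ and $x=\sum_{i\ge1}x_i2^{-i}$ in binary, $w_n(x)=\prod_i(-1)^{n_ix_{i+1}}$. With $\oplus$ denoting addition of digits modulo $2$, we have $w_nw_{n'}=w_{n\oplus n'}$ and $w_n(x\oplus y)=w_n(x)w_n(y)$. The operator $\mathbb E_k=T_{[0,2^k)}$ averages over the dyadic intervals of length $2^{-k}$.

A \emph{tile} over a dyadic interval $I$ is a pair $s=(I,n)$, $n\in\mathbb N$. Its frequency interval and wave packet are
\[
\omega_s=\big[n/|I|,(n+1)/|I|\big),\qquad w_s=|I|^{-1/2}w_{n/|I|}\one_I .
\]
The wave packets over $I$ are the rescaled Walsh basis of $L^2(I)$. The Walsh spectrum of $w_s$ is $\omega_s$, so $T_mw_s=cw_s$ if $m=c$ on $\omega_s$. As $n$ runs through a block other than $\{0\}$, the intervals $\omega_s$ partition a block.

\subsection{Zygmund's inequality}
For coefficients on the circle, the blocks are $\{0\}$ and $\pm[2^k,2^{k+1})$, $k\ge0$. We use the convention $0^0=1$.

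\begin{lemma}\label{l:Z}
Let $1\le p\le2$ and $a=q(1/p-1/2)$. Suppose that $o_n\ge0$ and $\sum_{n\in B}o_n^q\le1$ for every block $B$. Then the Walsh coefficients of a function on $[0,1)$ satisfy
\[
\sum_no_n^{2a}|\widehat f(n)|^2\lesssim\kappa_p^2\|f\|_{X_p}^2
\]
with an absolute constant. The same holds for Fourier coefficients on the circle, with a constant depending on $p$.
\end{lemma}

\begin{proof}
Since $2a/q+2/p'=1$, H\"older's inequality bounds the left side by $\sum_B\|\widehat f\|_{\ell^{p'}(B)}^2$. For $p=1$, choose one frequency in each block and apply Zygmund's inequality: a lacunary sequence of coefficients has $\ell^2$ norm $\lesssim\|f\|_{X_1}$ \cite[Ch.~XII, Thm.~7.6]{Zyg}. In the Walsh case the chosen characters are independent, and this is the dual of Khintchine's inequality in $\exp(L^2)$.

For $p>1$, the Hausdorff-Young inequality gives the bound $\sum_B\|T_Bf\|_p^2$. On the circle this is $\lesssim\|f\|_p^2$ by the inequalities of Minkowski and Littlewood-Paley, as in \cite{Kel}. In the Walsh case we use the inequality \cite{BCL}
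\[
\|u+v\|_p^2+\|u-v\|_p^2\ge2\|u\|_p^2+2(p-1)\|v\|_p^2
\]
with $u=\mathbb E_kf$ and $v=\mathbb E_{k+1}f-\mathbb E_kf$. The functions $u\pm v$ are equidistributed, so $(p-1)\|v\|_p^2\le\|\mathbb E_{k+1}f\|_p^2-\|\mathbb E_kf\|_p^2$. Sum over $k$.
\end{proof}

We will also use two elementary bounds for the Orlicz average, valid for $1<r\le2$ and $A\ge\max\{1,\la f\ra_I\}$:
\begin{equation}\label{e:orlicz}
\la f\ra_{I,X_1}\lesssim\kappa_r\la f\ra_{I,r},\qquad\la f\ra_{I,X_1}\lesssim A\log^{1/2}(e+\|f\|_\infty).
\end{equation}

\subsection{Riesz products}
Let $e_1,\dots,e_L$ be nonconstant Walsh functions from distinct blocks, or the exponentials $e^{2\pi i4^jx}$, $1\le j\le L$. For integers $1\le N\le L$ put
\[
\Pi_N=\prod_{j=1}^L\big(1+\sqrt{N/L}\,\operatorname{Re}e_j\big).
\]
Then $\Pi_N\ge0$, $\|\Pi_N\|_1=1$ and $\|\Pi_N\|_2^2\le(1+N/L)^L\le e^N$. By H\"older's inequality,
\begin{equation}\label{e:riesz}
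\|\Pi_N\|_{1+1/N}\le\|\Pi_N\|_2^{2/(N+1)}\le e .
\end{equation}

\section{The Key Decomposition}\label{s:core}

\subsection{The Walsh case}
Let $\mathcal P$ be a finite partition of a dyadic interval $I_0$ into dyadic intervals. In this subsection $s$ ranges over the tiles over members of $\mathcal P$, so the $w_s$ are an orthonormal basis of $L^2(I_0)$. For $f,g\in L^2(I_0)$ define
\[
\Lambda_m(f,g)=\la T_mf,g\ra-\sum_{I\in\mathcal P}\la T_m(f\one_I),g\one_I\ra .
\]
Clearly $|\Lambda_m(f,g)|\le2\|m\|_\infty\|f\|_2\|g\|_2$. Moreover,
\begin{equation}\label{e:null}
\Lambda_m(w_s,g)=\Lambda_m(f,w_s)=0\qquad\text{if $m$ is constant on }\omega_s .
\end{equation}

\begin{lemma}\label{l:keyW}
Let $m$ be bounded and $a_1+a_2=1$. The inequality
\[
|\Lambda_m(f,g)|\le C\Big(\sum_so_s^{2a_1}|\la f,w_s\ra|^2\Big)^{1/2}\Big(\sum_so_s^{2a_2}|\la g,w_s\ra|^2\Big)^{1/2}
\]
holds in each of the following cases.
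\begin{enumerate}
\item[(i)] $a_1,a_2>0$, $C=C(a_1,a_2)$, and $o_s=\max_{\xi,\xi'\in\omega_s}|m(\xi)-m(\xi')|$.
\item[(ii)] $a_1,a_2\ge0$, $C=2$, and $o_s=\max_{\omega_s}|m|$ if $m$ is not constant on $\omega_s$, while $o_s=0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $f$ and $g$ are finite combinations of wave packets. By \eqref{e:null}, we may also discard all tiles on which $m$ is constant.

(i) Let $f_k$ and $g_k$ be the projections of $f$ and $g$ onto the tiles with $2^{-k-1}<o_s\le2^{-k}$. The maximal intervals among the $\omega_s$ that occur in $f_k$ are disjoint. On each of them replace $m$ by one of its values there, and call the result $\tilde m$. Then $\|m-\tilde m\|_\infty\le2^{-k}$, and $\Lambda_{\tilde m}(f_k,\cdot)=0$ by \eqref{e:null}. The same argument applies to $g_l$. Hence
\[
|\Lambda_m(f_k,g_l)|\le2\cdot2^{-\max\{k,l\}}\|f_k\|_2\|g_l\|_2 .
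\]
Now $2^{-\max\{k,l\}}\le2^{-a_1k}2^{-a_2l}2^{-\min\{a_1,a_2\}|k-l|}$. By Young's inequality, for nonnegative sequences,
\begin{equation}\label{e:schur}
\sum_{k,l}2^{-\max\{k,l\}}x_ky_l\lesssim\Big(\sum_k4^{-a_1k}x_k^2\Big)^{1/2}\Big(\sum_l4^{-a_2l}y_l^2\Big)^{1/2}.
\end{equation}
This proves (i).

(ii) We have $|\la T_mf,g\ra|\le\|T_{|m|^{a_1}}f\|_2\|T_{|m|^{a_2}}g\|_2$. The projection onto $\{|m|^{2a}>t\}$ annihilates the remaining wave packets with $o_s^{2a}\le t$. Therefore
\[
\|T_{|m|^a}f\|_2^2=\int_0^\infty\|T_{\{|m|^{2a}>t\}}f\|_2^2\,dt\le\sum_so_s^{2a}|\la f,w_s\ra|^2 .
\]
Apply this to $f,g$ and to each pair $f\one_I,g\one_I$, and use the Cauchy-Schwarz inequality in $I$.
\end{proof}

\subsection{The Fourier case}
Let $E\subset\mathbb R$ be open and of finite measure. Let $\mathcal W$ consist of the maximal dyadic intervals $I$ with $9I\subset E$. These partition $E$. Each has two neighbours, and the lengths of neighbours differ by a factor of at most $2$. Write $I\sim J$ if $I$ and $J$ are equal or adjacent, and put $I^*=\bigcup_{J\sim I}J\subset5I$.

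Let $\chi_I$ be a fixed smooth bump rescaled to $I$, equal to $1$ on $I$ and supported in $\frac54I$. The intervals $\frac54I$ lie in $E$, and $\frac54I\cap\frac54J=\emptyset$ unless $I\sim J$. As in \cite{BCD}, we use a local Fourier expansion. For $n\in\mathbb Z$ put
\[
\xi_{I,n}=\frac n{2|I|},\qquad\varphi_{I,n}(x)=|I|^{-1/2}\chi_I(x)e^{2\pi i\xi_{I,n}x}.
\]
Expanding $f\one_I$ in a Fourier series on $2I$ gives $f\one_I=\sum_nc_{I,n}(f)\varphi_{I,n}$. Here $c_{I,n}(f)$ is $|I|^{1/2}$ times the $n$th Fourier coefficient. By bounded overlap we have the Bessel inequality $\|\sum d_{I,n}\varphi_{I,n}\|_2\lesssim\|d\|_{\ell^2}$.

\begin{lemma}\label{l:keyF}
Let $\|m\|_{V_q}=1$. There are numbers $o_{I,n}>0$ with $\sum_{n\in B}o_{I,n}^q\lesssim1$ for all $I\in\mathcal W$ and all blocks $B$ of integers, such that for $a_1,a_2>0$ with $a_1+a_2=1$,
\[
\Big|\la T_mf,g\ra-\sum_{I\in\mathcal W}\la T_m(f\one_{I^*}),g\one_I\ra\Big|\lesssim\mathcal N_{a_1}(f)\,\mathcal N_{a_2}(g),\qquad f,g\in L^2 .
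\]
Here $\mathcal N_a(f)^2=\|f\one_{E^c}\|_2^2+\sum_{I,n}o_{I,n}^{2a}|c_{I,n}(f)|^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: the numbers $o_{I,n}$.} There is a function $\tau$, nondecreasing on each open half-line and increasing by $O(1)$ across each block, such that
\[
|m(\xi)-m(\xi')|^q\le|\tau(\xi)-\tau(\xi')|\qquad(\xi\xi'>0).
\]
Indeed, within a block use the $q$th power of the running $q$-variation, and insert a jump of $2^q$ between consecutive blocks. With $d\tau$ the Stieltjes measure, set $o_{I,0}=1$ and
\[
o_{I,n}^q=n^{-2}+\int_{Z_{I,n}}\frac{d\tau(\zeta)}{(1+|I||\zeta-\xi_{I,n}|)^2},\qquad Z_{I,n}=\{\zeta:|\zeta-\xi_{I,n}|\le\tfrac12|\xi_{I,n}|\}.
\]
As $n$ runs through a block, the intervals $Z_{I,n}$ stay within boundedly many blocks. So $\sum_{n\in B}o_{I,n}^q\lesssim1$. Also,
\begin{equation}\label{e:tau}
|\tau(\xi)-\tau(\xi_{I,n})|\le(1+|I||\xi-\xi_{I,n}|)^2o_{I,n}^q,\qquad\xi\in Z_{I,n}.
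\end{equation}

\emph{Step 2: tails.} Let $\tilde\chi_I(x)=(1+\dist(x,I)/|I|)^{-2}$. Suppose that a symbol $\theta$ satisfies $|\theta^{(j)}|\lesssim|I|^j$ for $j\le2$, and vanishes where $|I||\xi-\xi_{I,n}|<R$. Two integrations by parts give
\begin{equation}\label{e:tail}
|T_\theta\varphi_{I,n}|\lesssim(1+R)^{-8}|I|^{-1/2}\tilde\chi_I .
\end{equation}
Since $\int\tilde\chi_I|h|\lesssim\int_I\M h$ and the $I$ are disjoint, duality gives $\|\sum_Id_I|I|^{-1/2}\tilde\chi_I\|_2\lesssim\|d\|_{\ell^2}$. Hence, by Cauchy-Schwarz, if $|b_{I,n}|\lesssim t_{I,n}|I|^{-1/2}\tilde\chi_I$ and $\sup_I\sum_nt_{I,n}\lesssim1$, then
\begin{equation}\label{e:tailsum}
\Big\|\sum d_{I,n}b_{I,n}\Big\|_2^2\lesssim\sum|d_{I,n}|^2t_{I,n}.
\end{equation}

For $n\ne0$ write $\varphi_{I,n}=\varphi'_{I,n}+\varphi''_{I,n}$. The first term is obtained by a smooth frequency cutoff adapted to $Z_{I,n}$, supported there and equal to $1$ on its middle half. By \eqref{e:tail} and \eqref{e:tailsum},
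\begin{equation}\label{e:second}
\Big\|\sum d_{I,n}\varphi''_{I,n}\Big\|_2^2\lesssim\sum|d_{I,n}|^2n^{-8}.
\end{equation}
In particular the $\varphi'_{I,n}$ satisfy a Bessel inequality. Next, for any interval $\alpha$,
\begin{equation}\label{e:single}
\Big\|T_\alpha\sum d_{I,n}\varphi'_{I,n}\Big\|_2^2\lesssim\sum|d_{I,n}|^2\big(1+|I|\dist(\xi_{I,n},\alpha)\big)^{-8}.
\end{equation}
For the terms with $\dist(\xi_{I,n},\alpha)\le2/|I|$ this is the Bessel inequality. In the other terms we may replace $\varphi'_{I,n}$ by $T_{\theta_I}\varphi'_{I,n}$, where $\theta_I$ is a smooth cutoff equal to $1$ on $\alpha$ and supported within $1/|I|$ of $\alpha$. Then \eqref{e:tail} and \eqref{e:tailsum} apply.

\emph{Step 3: the main estimate.} Let $\epsilon\le1/2$, and suppose that $d_{I,n}=0$ unless $o_{I,n}\le\epsilon$. We claim that
\begin{equation}\label{e:claim}
\Big\|\sum d_{I,n}\big(T_m-m(\xi_{I,n})\big)\varphi_{I,n}\Big\|_2\lesssim\epsilon\|d\|_{\ell^2}.
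\end{equation}
Only terms with $n\neq0$ and $n^{-2}\le\epsilon$ occur. So by \eqref{e:second} we may replace $\varphi_{I,n}$ with $\varphi'_{I,n}$.

Partition each half-line into the nonempty sets $\alpha=\{j\epsilon^q\le\tau<(j+1)\epsilon^q\}$, $j\in\mathbb Z$. These are intervals. If $m_\alpha$ is a value of $m$ on $\alpha$, then $|m-m_\alpha|\le\epsilon$ there. By the Bessel inequality we may therefore replace $T_m$ with $\sum_\alpha m_\alpha T_\alpha$. By orthogonality and \eqref{e:single}, the square of the resulting norm is at most a multiple of
\[
\sum_{I,n}|d_{I,n}|^2\sum_{\alpha:\ \alpha\cap Z_{I,n}\ne\emptyset}|m_\alpha-m(\xi_{I,n})|^2\big(1+|I|\dist(\xi_{I,n},\alpha)\big)^{-8}.
\]
Let $R\ge1$. By \eqref{e:tau}, only $O(R^2)$ intervals in the inner sum lie within $R/|I|$ of $\xi_{I,n}$, and each of them has $|m_\alpha-m(\xi_{I,n})|\lesssim R^2\epsilon$. Summing over dyadic $R$, the inner sum is $\lesssim\epsilon^2\sum_RR^{6-8}\lesssim\epsilon^2$. This proves \eqref{e:claim}.

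\emph{Step 4: summation.} Consider families $\mathbf f=(f_\infty,(f_I)_{I\in\mathcal W})$, with $f_\infty$ vanishing on $E$ and $f_I$ supported in $\frac54I$. The form
\[
\Lambda(\mathbf f,\mathbf g)=\Big\la T_m\Big(f_\infty+\sum f_I\Big),g_\infty+\sum g_J\Big\ra-\sum_{I\sim J}\la T_mf_I,g_J\ra
\]
is bounded for the $\ell^2(L^2)$ norm. We must estimate it on $(f\one_{E^c},(f\one_I))$ and the corresponding family for $g$.

For $k\ge1$, let $\mathbf f_k$ collect the terms $c_{I,n}(f)\varphi_{I,n}$ with $2^{-k-1}<o_{I,n}\le2^{-k}$. Let $\mathbf f_0$ contain the other terms and $f\one_{E^c}$. Let $x_k$ be the $\ell^2$ norm of the coefficients in $\mathbf f_k$, with $\|f\one_{E^c}\|_2$ added when $k=0$. Define $\mathbf g_l$ and $y_l$ in the same way.

Suppose $k\ge\max\{l,1\}$, and denote the components of $\mathbf f_k,\mathbf g_l$ by $f_I,g_J,g_\infty$. Let $r_I$ be the sum of $c_{I,n}(f)(T_m-m(\xi_{I,n}))\varphi_{I,n}$ over the $n$ occurring in $f_I$. Then $T_mf_I-r_I$ is supported in $\frac54I$. Consequently
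\[
\Lambda(\mathbf f_k,\mathbf g_l)=\Big\la\sum r_I,g_\infty+\sum g_J\Big\ra-\sum_{I\sim J}\la r_I,g_J\ra .
\]
Apply \eqref{e:claim} to $\sum r_I$ and to each $r_I$ separately. This gives $|\Lambda(\mathbf f_k,\mathbf g_l)|\lesssim2^{-\max\{k,l\}}x_ky_l$. The case $l>k$ is symmetric, since $T_m^*=T_{\overline m}$, and the case $k=l=0$ is trivial. Now use \eqref{e:schur}.
\end{proof}

\section{Sparse Bounds for Multipliers}\label{s:mult}

We prove the upper bounds in Theorem~\ref{t:main} and Theorem~\ref{t:walsh}(1). If \eqref{e:region} holds, we can decrease $p_1$ and $p_2$ until
\[
1\le p_1,p_2<2,\qquad 1/p_1+1/p_2=1+1/q .
\]
The averages $\la f\ra_{I,X_p}$ increase with $p$, up to constants, so it suffices to treat this case. Put $a_i=q(1/p_i-1/2)$. Then $a_1+a_2=1$, and $a_i>0$ when $p_i<2$.

\subsection{The Walsh case}
Assume that $\|m\|_{V_q}=1$, or that $m$ is an $R_q$-atom. We may take $f$ and $g$ to be constant on dyadic intervals of length $2^{-K}$. Indeed, $\mathbb E_Kf\to f$ in $L^2$, and $\mathbb E_K$ does not increase the averages over dyadic intervals of length at least $2^{-K}$. Only such intervals will be used.

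Given such an interval $I_0$, normalize so that $\la f\ra_{I_0,X_{p_1}}=\la g\ra_{I_0,X_{p_2}}=1$. Let $\mathcal I$ consist of the maximal dyadic subintervals on which one of the two averages exceeds $4$. By convexity of the Young functions, their total length is at most $|I_0|/2$. Complete $\mathcal I$ to a partition $\mathcal P$ of $I_0$ with intervals of length $2^{-K}$. Both averages are at most $8$ on every member of $\mathcal P$.

For $m\in V_q$ use Lemma~\ref{l:keyW}(i). The intervals $\omega_{(I,n)}$ are disjoint, so $\sum_{n\in B}o_{(I,n)}^q\le1$ for blocks $B\ne\{0\}$, and $o_{(I,0)}\le2$. For an $R_q$-atom use Lemma~\ref{l:keyW}(ii). Each interval $\alpha$ of the atom meets at most two of the $\omega_{(I,n)}$ without containing them, so $\sum_{n\in B}o_{(I,n)}^q\le2$. In both cases Lemma~\ref{l:Z}, rescaled to each $I\in\mathcal P$, gives
\[
|\Lambda_m(f\one_{I_0},g\one_{I_0})|\lesssim\kappa_{p_1}\kappa_{p_2}|I_0| .
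\]
The constant is absolute for atoms. On $I\in\mathcal P\setminus\mathcal I$ the functions $f,g$ are constant, so $|\la T_m(f\one_I),g\one_I\ra|\lesssim|I|$. Undoing the normalization,
\[
|\la T_m(f\one_{I_0}),g\one_{I_0}\ra|\le C\kappa_{p_1}\kappa_{p_2}|I_0|\la f\ra_{I_0,X_{p_1}}\la g\ra_{I_0,X_{p_2}}+\sum_{I\in\mathcal I}|\la T_m(f\one_I),g\one_I\ra| .
\]
Iterate from $I_0=[0,1)$. The process terminates, and the selected intervals are sparse.

\subsection{The Fourier case}
Let $\|m\|_{V_q}=1$. Suppose that $g$ is supported in a dyadic interval $I_0$, that $f$ is supported in $5I_0$, and that $\la f\ra_{5I_0,X_{p_1}}=\la g\ra_{5I_0,X_{p_2}}=1$. Let $E$ be the union of the open intervals on which one of the two averages exceeds a large constant. By the covering lemma, $|E|\le|I_0|/2$.

Off $E$ we have $|f|,|g|\lesssim1$ almost everywhere. For $I\in\mathcal W$ a fixed dilate of $I$ meets $E^c$, so both averages on $2I$ are $O(1)$. By Lemma~\ref{l:Z}, $\mathcal N_{a_1}(f)^2+\mathcal N_{a_2}(g)^2\lesssim|I_0|$. Lemma~\ref{l:keyF} now gives, without the normalization,
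\[
|\la T_mf,g\ra|\le C|I_0|\la f\ra_{5I_0,X_{p_1}}\la g\ra_{5I_0,X_{p_2}}+\sum_{I\in\mathcal W,\ I\subset I_0}|\la T_m(f\one_{I^*}),g\one_I\ra| .
\]
Since $I^*\subset5I$, we can iterate. After $n$ steps the remainder is $O(2^{-n}|I_0|\|f\|_\infty\|g\|_\infty)$. The selected intervals contain disjoint subsets of half their measure, so their fivefold dilates are sparse. To start, cover the supports of $f$ and $g$ by two adjacent dyadic intervals of equal length, and split $g$ accordingly.

\section{The Square Function Bound}\label{s:square}

We prove \eqref{e:r} for $r=1$ and the Walsh square function $S_\lambda$. As before, $f$ and $g$ may be taken to be step functions. Let $\alpha_k$ be the frequency intervals of $S_\lambda$. Then $\la S_\lambda f,g\ra=\sum_k\la T_{\alpha_k}f,g_k\ra$ for step functions $g_k$ with $\sum_k|g_k|^2\le g^2$.

Run the Walsh recursion of \S\ref{s:mult} with the averages $\la f\ra_{I,X_1}$ and $\la g\ra_I$, normalized on $I_0$. The intervals in $\mathcal P\setminus\mathcal I$ are again handled by the $L^2$ bound. Let $\partial_k$ be the set of tiles over $\mathcal P$ on which $\one_{\alpha_k}$ is not constant. Let $g_k^\sharp$ be the projection of $g_k$ onto $\partial_k$, and $f^\sharp$ the projection of $f$ onto $\bigcup_k\partial_k$. By \eqref{e:null} and the disjointness of the $\alpha_k$,
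\[
\Big|\sum_k\Lambda_{\one_{\alpha_k}}(f\one_{I_0},g_k\one_{I_0})\Big|\le2\|f^\sharp\|_2\Big(\sum_k\|g_k^\sharp\|_2^2\Big)^{1/2}.
\]
A block contains at most one power of $\lambda$. So over each $I$ the set $\bigcup_k\partial_k$ has at most one tile $(I,n)$ with $n$ in a given block, and Lemma~\ref{l:Z} gives $\|f^\sharp\|_2^2\lesssim|I_0|$. Each $\partial_k$ has at most two tiles over $I$. By Minkowski's inequality,
\[
\sum_k\|g_k^\sharp\|_2^2\le2\sum_{I\in\mathcal P}|I|\sum_k\la g_k\ra_I^2\le2\sum_{I\in\mathcal P}|I|\la g\ra_I^2\lesssim|I_0| .
\]
This completes the recursive step.

\section{Proof of Theorem \ref{t:weight}}\label{s:weight}

\subsection{The upper bounds}
In the Fourier setting these are \eqref{e:lerner}. In the Walsh setting, put $\sigma=w^{1-p'}$, so that $[\sigma]_{A_{p'}}=[w]_{A_p}^{1/(p-1)}$. We use two known facts. First, $\la\sigma\ra_{I,t}\le2\la\sigma\ra_I$ when $t-1\le c/[\sigma]_{A_{p'}}$ \cite{HP}. Second, for sparse $\mathcal S$ \cite{CMP},
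\begin{equation}\label{e:A2}
\sum_{I\in\mathcal S}|I|\la f\ra_I\la g\ra_I\lesssim[w]_{A_p}^{\max\{1,1/(p-1)\}}\|f\|_{L^p(w)}\|g\|_{L^{p'}(\sigma)}.
\end{equation}

Let $s=(1+p)/2$ and $r=1+c_p/[\sigma]_{A_{p'}}$, with $c_p$ so small that $t=r(s-1)/(s-r)$ is admissible in the first fact. Write $|f|=h\sigma$. By H\"older's inequality,
\[
\la f\ra_{I,r}\le\la h^s\sigma\ra_I^{1/s}\la\sigma\ra_{I,t}^{1-1/s}\le2\la\tilde f\ra_I,\qquad\tilde f=\sigma\,(\M^\sigma h^s)^{1/s}.
\]
Here $\M^\sigma$ is the dyadic maximal operator for $\sigma\,dx$. By Doob's inequality, $\|\tilde f\|_{L^p(w)}\lesssim\|f\|_{L^p(w)}$. By \eqref{e:orlicz}, $\la f\ra_{I,X_1}\lesssim[w]_{A_p}^{1/(2(p-1))}\la\tilde f\ra_I$. In the same way $\la g\ra_{I,X_1}\lesssim[w]_{A_p}^{1/2}\la\tilde g\ra_I$, with $\|\tilde g\|_{L^{p'}(\sigma)}\lesssim\|g\|_{L^{p'}(\sigma)}$. Combine these with \eqref{e:A2}, the $(X_1,L^1)$ bound for $S_\lambda$, and the $(X_1,X_1)$ bound for $V_1$.

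\subsection{Test functions}
The lower bounds come from two effects at widely separated scales. At the coarse scale, a single jump of the symbol acts like a Hilbert transform. At the fine scale, Riesz products excite many jumps at once. The two effects multiply, whereas their costs in the $A_p$ characteristic do not.

Given an integer $L\ge1$ and a dyadic number $0<h\le1$, put
\[
J_l=h[2^{-l-1},2^{-l}),\qquad\Phi=\bigcup_{0\le l<L}J_l,\qquad\Gamma=\bigcup_{L<l\le2L}J_l .
\]

\begin{lemma}\label{l:test}
For every $L$ there are $h$, a period $\eta\le4^{-L-1}h$, real functions $\phi,\gamma$ with
\[
|\phi|=\one_\Phi,\qquad|\gamma|=\sum_{L<l\le2L}2^l\one_{J_l},
\]
characters $e_1,\dots,e_L$ of period $\eta$, and distinct projections $\Delta_1,\dots,\Delta_L$ from the definition of $S_\lambda$, with the following property. For $1\le N\le L$, the function $F_N=\Pi_N-1$ formed from the $e_j$ satisfies $\la F_N\ra_{[0,\eta),1+1/N}\lesssim1$, and each of
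\begin{equation}\label{e:three}
|\la P_\lambda(\phi F_N),\gamma F_L\ra|,\qquad\Big|\sum_j\la\Delta_j(\phi F_N),\gamma e_j\ra\Big|,\qquad\Big|\sum_j\la\Delta_j(\gamma F_N),\phi e_j\ra\Big|
\end{equation}
is $\gtrsim hL^2\sqrt{NL}$.
\end{lemma}

\begin{proof}
In both settings the bound on $F_N$ will be \eqref{e:riesz}.

\emph{The Fourier case.} Take $h=1$, $\phi,\gamma\ge0$, $\eta=4^{-b}$ and $e_j(x)=e^{2\pi i4^jx/\eta}$. Let $\Delta_j$ project onto $\frac124^j\le\eta|\xi|<4^j$. Since $\phi$ and $\gamma$ have disjoint supports, $\int\widehat\phi\,\overline{\widehat\gamma}=0$, and $Z=\int_0^\infty\widehat\phi\,\overline{\widehat\gamma}$ satisfies
\[
|Z|=\frac1{2\pi}\int_\Gamma\int_\Phi\frac{\gamma(x)}{y-x}\,dy\,dx\gtrsim L^2 .
\]
The symbols of $P_2$ and $\Delta_j$ have the form $\mu(\eta\xi)$, with $\mu$ independent of $b$ and continuous away from $0$ and the points $\pm2^k$. For nonzero integers $n,n'$,
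\[
\la T_{\mu(\eta\cdot)}(\phi e^{2\pi inx/\eta}),\gamma e^{2\pi in'x/\eta}\ra=\int\mu(n+\eta\xi)\,\widehat\phi(\xi)\,\overline{\widehat\gamma\big(\xi+(n-n')/\eta\big)}\,d\xi .
\]
As $b\to\infty$, this tends to $0$ if $n\ne n'$, and to $(\mu(n+)-\mu(n-))Z$ if $n=n'$.

The frequencies of $F_N$, multiplied by $\eta$, are the nonzero sums $\sum\varepsilon_j4^j$ with $\varepsilon_j\in\{0,\pm1\}$. Each has modulus in some interval $(\frac234^j,\frac434^j)$. So the only powers of $2$ among them are the $4^j$, where the coefficient is $\frac12\sqrt{N/L}$. At $4^j$ the symbols of $P_2$ and $\Delta_j$ jump by $-1$, and the symbol of $P_2$ vanishes on the negative axis. Hence the three quantities in \eqref{e:three} tend to $\frac14\sqrt{NL}\,|Z|$, $\frac12\sqrt{NL}\,|Z|$ and $\frac12\sqrt{NL}\,|Z|$. Take $b$ large.

\emph{The Walsh case.} Fix an odd prime $\mathfrak p$ not dividing $\lambda$. The numbers $n_j=(\lambda^{j(\mathfrak p-1)}-1)/\mathfrak p$, $j\ge1$, are integers with $n_{j+1}\ge2n_j$. Since $\log_2\lambda$ is irrational, there are arbitrarily large $b$ and even $k_0$ for which $\lambda^{k_0}2^{-b}$ is as close to $1/\mathfrak p$ as we wish. Put $\eta=2^{-b}$, $h=4^{L+1}\eta$ and $k_j=k_0+j(\mathfrak p-1)$. Then
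\[
\lambda^{k_j}=2^bn_j+\nu_j,\qquad1\le j\le L,
\]
where all $\eta\nu_j$ are as close to $1/\mathfrak p$ as we wish. Set $e_j=w_{2^bn_j}$ and $\Delta_j=T_{[\lambda^{k_j-1},\lambda^{k_j})}$.

Let $\{t\}\in[-\frac12,\frac12)$ denote $t$ modulo $1$. On $J_l$, the function $w_n$ does not depend on the digits of $n$ of value less than $1/(2|J_l|)$, and it changes sign with the digit of that value. Therefore
\[
\sum_{n<\nu}w_n=w_\nu\,|J_l|^{-1}\{\nu|J_l|\}\qquad\text{on }J_l .
\]
Now $\nu_j|J_l|$ is close to $2^{2L+1-l}/\mathfrak p$, which is not in $\frac12\mathbb Z$. So for $0\le l<L$ there are signs $\varepsilon_l$ with $\varepsilon_l\{\nu_j|J_l|\}\ge1/(2\mathfrak p)$ for all $j$. Also, the first $2L+2$ binary digits of $\eta\nu_j$ are those of $1/\mathfrak p$. Hence all the $w_{\nu_j}$ agree on $[0,h)$ with one function $\chi$.

Set $\phi=\chi\sum_{l<L}\varepsilon_l\one_{J_l}$ and $\gamma=\chi|\gamma|$. If $x\in\Gamma$ and $y\in J_l\subset\Phi$, then $x\oplus y\in J_l$. It follows that
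\begin{equation}\label{e:dirichlet}
\la T_{[0,\nu_j)}\phi,\gamma\ra=\la T_{[0,\nu_j)}\gamma,\phi\ra=\|\gamma\|_1\sum_{l<L}\varepsilon_l\{\nu_j|J_l|\}\ge\frac{hL^2}{4\mathfrak p}.
\end{equation}

The functions $\phi,\gamma$ are constant on dyadic intervals of length $\eta$. So $\phi w_{2^bn}$ and $\gamma w_{2^bn}$ have spectrum in the window $W_n=[2^bn,2^b(n+1))$, and different windows do not interact. If the symbol is constant on $W_n$, that window contributes a multiple of $\la\phi,\gamma\ra=0$.

Every $w_{2^bn}$ occurring in $F_N$ has $n$ in the same block as some $n_j$. Then $W_n$ lies in the block of $\lambda^{k_j}$, which contains no other power of $\lambda$. So only the windows $W_{n_j}$ contribute. On $W_{n_j}$, the symbols of $P_\lambda$ and $\Delta_j$ both equal $\one_{[0,\nu_j)}(\cdot-2^bn_j)$. Each quantity in \eqref{e:three} is thus $\sqrt{N/L}\sum_j\la T_{[0,\nu_j)}\phi,\gamma\ra$, and \eqref{e:dirichlet} completes the proof.
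\end{proof}

\subsection{The weight}
The next construction is in the spirit of Rubio de Francia's extrapolation; compare \cite{LPR}. It is carried out on $\mathbb R$, with all intervals. In the Walsh setting we restrict the weight to $[0,1)$.

\begin{lemma}\label{l:weight}
Keep the notation of Lemma~\ref{l:test}, and let $1<s<\infty$. Let $F,G$ be bounded and $\eta$-periodic, with $\la F\ra_{[0,\eta),1+1/N}\lesssim1$ and $\la G\ra_{[0,\eta),1+1/L}\lesssim1$. There is a weight $W$ with
\[
[W]_{A_s}\lesssim\max\{L,N^{s-1}\},\qquad\|\phi F\|_{L^s(W)}\|\gamma G\|_{L^{s'}(W^{1-s'})}\lesssim hL .
\]
\end{lemma}

\begin{proof}
Let $r=1+1/N$, $\mu=|F|\one_\Phi$, and $U_F=1+\mu+N^{-1}\M_r\mu$. We claim:
\begin{enumerate}
\item[(a)] $[U_F]_{A_1}\lesssim N$;
\item[(b)] $U_F(x)\lesssim1$ if $\dist(x,\Phi)\ge\eta$;
\item[(c)] $\la U_F\ra_J\lesssim1$ if $|J|\ge\eta/2$.
\end{enumerate}
The Coifman-Rochberg inequality \cite{CR} states that $\M(\M_r\mu)\lesssim r'\M_r\mu$. So $\M U_F\lesssim1+\M_r\mu\le NU_F$, which is (a). By periodicity, $\la\mu\ra_{J,r}\lesssim1$ whenever $|J|\ge\eta$, which gives (b). For (c) we may take $|J|=\eta$. On $J$ we have $\M_r\mu\lesssim1+\M_r(\mu\one_{3J})$, and Kolmogorov's inequality gives $\la\M_r(\mu\one_{3J})\ra_J\lesssim r'\la\mu\ra_{3J,r}\lesssim N$.

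Define $U_G$ in the same way, with $G,\Gamma,L$ in place of $F,\Phi,N$. Let
\[
v(x)=1+\frac h{|x|+4^{-L}h},\qquad W=v\,U_G\,U_F^{1-s}.
\]
Direct integration shows that $[v]_{A_1}\lesssim L$ and $\int_0^hv\lesssim hL$. Also $v\simeq|\gamma|$ on $\Gamma$, and $v$ is comparable to a constant on each interval of length $\eta$.

Let $|J|\le\eta$. The gap $J_L$ between $\Gamma$ and $\Phi$ has length at least $4\eta$. By (b), either $U_F\simeq1$ or $U_G\simeq1$ on $J$. By (a), the $A_s$ product of $W$ on $J$ is $O(L)$ in the first case and $O(N^{s-1})$ in the second.

Let $|J|>\eta$. We have $W\le vU_G$ and $W^{1-s'}\le v^{1-s'}U_F$. Cut $J$ into pieces of length between $\eta/2$ and $\eta$, and use (c). This gives
\[
\la W\ra_J\la W^{1-s'}\ra_J^{s-1}\lesssim\la v\ra_J\la v^{1-s'}\ra_J^{s-1}\lesssim L .
\]

Finally, on $\Phi$ we have $U_G\lesssim1$ and $U_F\ge|F|$. So $\int|\phi F|^sW\lesssim\int_\Phi|F|v\lesssim hL$. Similarly $\int|\gamma G|^{s'}W^{1-s'}\lesssim\int_\Gamma|G|v\lesssim hL$.
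\end{proof}

\subsection{The lower bounds}
Let $p\ge2$ and $N=\lfloor L^{1/(p-1)}\rfloor$. Apply Lemma~\ref{l:weight} with $s=p$ and $F=F_N$, so that $[W]_{A_p}\lesssim L$. With $G=F_L$, the first quantity in \eqref{e:three} gives
\[
\|P_\lambda\|_{L^p(W)\to L^p(W)}\gtrsim L\sqrt{NL}\simeq L^{\beta_p}.
\]
The second quantity is at most $\sqrt L\,\la S_\lambda(\phi F_N),|\gamma|\ra$. So with $G=1$ we get
\[
\|S_\lambda\|_{L^p(W)\to L^p(W)}\gtrsim L\sqrt N\simeq L^{\alpha_p}.
\]

Let $p<2$. The bound for $P_\lambda$ follows by duality, since $\beta_p=\beta_{p'}/(p-1)$. For $S_\lambda$, apply Lemma~\ref{l:weight} with $s=p'$, $F=1$, $N=1$ and $G=F_L$. The weight $w=W^{1-p}$ has $[w]_{A_p}\lesssim L^{p-1}$. The third quantity in \eqref{e:three}, formed with $F_L$, gives
\[
\|S_\lambda\|_{L^p(w)\to L^p(w)}\gtrsim L^{3/2}=(L^{p-1})^{\alpha_p}.
\]
Since $L$ is arbitrary, the theorem follows for large $t$. For bounded $t$, take $w=1$.

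\section{Proof of the Lower Bounds on Sparse Forms}\label{s:lower}

\subsection{Completion of Theorem \ref{t:walsh}}
For part (1), let $m$ be the indicator of $\{2^j:j\ge1\}$. Put $N_i=\lfloor\kappa_{p_i}^2\rfloor$ and $L=\max\{N_1,N_2\}$, and form Riesz products from $e_j=w_{2^j}$. Take $f=\one_{[0,1/2)}\Pi_{N_1}$ and $g=\one_{[1/2,1)}\Pi_{N_2}$. Then $\la T_mf,g\ra=\frac14\sqrt{N_1N_2}$. The only dyadic interval meeting both supports is $[0,1)$, and there both averages are $O(1)$ by \eqref{e:riesz}.

For part (2), use the Walsh construction of Lemma~\ref{l:test}, with $f=\phi e_1$ and $g=|\gamma|$. The spectrum of $f$ lies in $W_{n_1}$. So $S_\lambda f$ and $S_2P_\lambda f$ are both at least $|\Delta_1f|$. By \eqref{e:dirichlet}, $\la|\Delta_1f|,g\ra\gtrsim hL^2$. Since $\|g\|_1=hL/2$, Jensen's inequality shows that the left side of \eqref{e:r} is $\gtrsim hL^{1+r}$.

On the right side, the intervals inside $[0,h)$ contribute $\lesssim\int_0^h\M g\lesssim L\int_0^hv\lesssim hL^2$. The intervals containing $[0,h)$ contribute $\lesssim hL\sum_I(h/|I|)^{r/2}\lesssim hL$. Letting $L\to\infty$ forces $r\le1$.

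\subsection{The first condition in \eqref{e:region}}
The sparse norm is a supremum of continuous seminorms on $V_q$. By the uniform boundedness principle, if it is always finite, then it is bounded on the unit ball of $V_q$. We assume this from now on, and deduce \eqref{e:region}.

All our functions will be supported in $[0,1]$. A sparse collection has $O(1)$ intervals meeting $[0,1]$ with length in $[2^k,2^{k+1})$, for each $k\ge-2$. Since $1/p_1+1/p_2>1$, summing over $k$ gives
\begin{equation}\label{e:large}
\sum_{I\in\mathcal S,\ |I|\ge1/4}|I|\la f\ra_{I,X_{p_1}}\la g\ra_{I,X_{p_2}}\lesssim\la f\ra_{[0,1],X_{p_1}}\la g\ra_{[0,1],X_{p_2}}.
\end{equation}

Let $J$ be a large power of $2$, $f=\one_{[0,1/J)}$ and $g=f(\cdot-\frac12)$. In the Walsh and Fourier settings, respectively, take
\[
m(n)=J^{-1/q}(-1)^n\one_{[0,J)}(n),\qquad m(\xi)=J^{-1/q}e^{-\pi i\xi}e^{-\xi^2/J^2}.
\]
Then $\|m\|_{V_q}\lesssim1$ and $\la T_mf,g\ra\simeq J^{-1-1/q}$. By \eqref{e:large}, the sparse forms are $O(J^{-1/p_1-1/p_2}\log J)$. Hence $1/p_1+1/p_2\le1+1/q$.

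\subsection{The second condition in \eqref{e:region}}
There is nothing to prove if $q<2$. Let $q\ge2$ and $1/p=1/2+1/q$. By symmetry, it suffices to reach a contradiction when $p_1\le p$.

We first build an example on the integers. Here $*$ is convolution for $+$ in the Fourier setting, and for $\oplus$ in the Walsh setting. For $x=\sum x_i2^i\ge0$, let $\rho(x)=\prod_i(-1)^{x_ix_{i+1}}$ be the Rudin-Shapiro sequence \cite{Rud}. For any unimodular numbers $z_i$,
\begin{equation}\label{e:RS}
\Big|\sum_{0\le x<2^l}\rho(x)\prod_iz_i^{x_i}\Big|\le2^{(l+1)/2}.
\end{equation}
Indeed, this sum is $A_l$, where $A_0=B_0=1$, $A_{l+1}=A_l+z_lB_l$ and $B_{l+1}=A_l-z_lB_l$. So $|A_l|^2+|B_l|^2=2^{l+1}$. The characters of both group laws have the form $\prod z_i^{x_i}$. Thus the Fourier or Walsh transform of
\[
k_l=2^{-l/p}\rho\,\one_{[0,2^l)}
\]
is bounded by $\sqrt2\,2^{-l/q}$.

Given integers $D,N\ge1$, put $l_j=jD+1$ and $n=l_N$. Norms and pairings of sequences are taken with $2^{-n}$ times counting measure, and convolutions with counting measure. Let
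\[
u_j=2^{l_j/p}\rho\,\one_{2^{l_j}\mathbb Z\cap[0,2^n)},\qquad u=\sum_{j=1}^Nu_j .
\]
Then $\|u_j\|_p=1$ and $\|u_j\|_2=2^{l_j/q}$. If $2^{l_j}$ divides $y$ and $0\le z<2^{l_j-1}$, then $y+z=y\oplus z$ and $\rho(y+z)=\rho(y)\rho(z)$. So in both settings, for $0\le x<2^n$,
\begin{align}
k_l*u_j(x)&=2^{(l_j-l)/p}\rho(x)\,\one\{x\bmod2^{l_j}<2^l\},&&l<l_j,\label{e:mainterm}\\
\|k_l*u_j\|_2&\le\sqrt2\,2^{-(l-l_j)/q},&&l\ge l_j.\label{e:errorterm}
\end{align}
The point is that all the terms \eqref{e:mainterm} have the sign of $\rho$.

For a sequence $a$ and a function $F$ supported in $[0,1)$, write $(a\otimes F)(t)=\sum_xa(x)F(2^nt-x)$.

\begin{lemma}\label{l:lift}
Let $k$ be a sum of distinct $k_l$ with $0\le l<n$, and let $H\ge1$ be an integer. There are $F,G$ supported in $[0,1)$, with $\|F\|_1=1$, $\|F\|_\infty\lesssim4^H$ and $|G|\le1$, and there is a symbol $m$, such that
\[
\la T_m(a\otimes F),a'\otimes G\ra=c_H\la k*a,a'\ra,\qquad c_H\gtrsim\sqrt H,
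\]
for sequences $a,a'$ on $[0,2^n)$. In the Fourier setting, $\|m\|_{V_q}\lesssim1$. In the Walsh setting, $T_m$ is an average of operators $w_tT_{m^t}w_t$ with $\|m^t\|_{V_q}\lesssim1$.
\end{lemma}

\begin{proof}
We use the following standard fact, valid as $1<q<\infty$. If $|\mu_l|\lesssim2^{-l/q}$ and $\mu_l$ has Lipschitz constant $O(2^{l(1-1/q)})$, then $\sum_l\mu_l$ is bounded and H\"older continuous of order $1/q$. It therefore has bounded $q$-variation on unit intervals.

\emph{The Fourier case.} By \eqref{e:RS} and Bernstein's inequality, this fact applies to $\mu(s)=\sum_xk(x)e^{-2\pi ixs}$. Let $\theta_0\ge0$ be smooth, supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$. Put
\[
\theta(t)=\theta_0(t)\sum_{j=1}^He^{2\pi i4^jt},\qquad m(\xi)=\mu(2^{-n}\xi)\,\widehat\theta(2^{-n}\xi).
\]
The $q$-variation of $\mu\widehat\theta$ on $[\nu,\nu+1]$ is $\lesssim\sum_j(1+|\nu-4^j|)^{-2}$. Summing over the unit intervals that meet a block gives $\|m\|_{V_q}\lesssim1$.

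Let $F$ be the $L^1$-normalized indicator of $[\frac12,\frac12+c4^{-H}]$. Then $\theta*F$ is supported in $[0,1)$, and $T_m(a\otimes F)=(k*a)\otimes(\theta*F)$. By lacunarity, $\|\theta\|_1\gtrsim\sqrt H$. Since $\|\theta'\|_\infty\lesssim4^H$, also $\|\theta*F\|_1\gtrsim\sqrt H$ if $c$ is small. Let $G$ be the complex sign of $\theta*F$.

\emph{The Walsh case.} For $0\le\xi<2^n$ let $\mu_l(\xi)=\sum_xk_l(x)w_\xi(2^{-n}x)$, and let $\mu=\sum\mu_l$, summed over the $l$ occurring in $k$. Set $m(2^{n+j}+\xi)=\mu(\xi)$ for $0\le j<H$, and $m=0$ elsewhere. With $F=2^H\one_{[0,2^{-H})}$ we have
\[
T_m(a\otimes F)=(k*a)\otimes\sum_{j<H}w_{2^j}.
\]
Let $G$ be the sign of the last sum, and apply Khintchine's inequality.

It remains to remove the jumps of $\mu_l$, which is constant on dyadic intervals of length $2^{n-l}$. Let $\beta(s)=4\dist(s,\mathbb Z)$. For integers $0\le t<2^n$ put
\[
\mu^t(\xi)=\sum_l\mu_l(\xi\oplus t)\,\beta\big(2^{l-n}(\xi+\tfrac12)\big).
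\]
In the variable $2^{-n}(\xi+\frac12)$, the tent function vanishes where $\mu_l(\cdot\oplus t)$ jumps. So the fact above applies, and $\mu^t$ has bounded $q$-variation. Form $m^t$ from $\mu^t$ as $m$ was formed from $\mu$. Since $l<n$, each tent factor has mean $1$ over $0\le\xi<2^n$. Hence $\mu(\xi)$ is the average over $t$ of $\mu^t(\xi\oplus t)$. Finally, $w_tT_{m^t}w_t$ has symbol $m^t(\cdot\oplus t)$.
\end{proof}

Sparse norms are convex and invariant under modulation. So under our standing assumption, the operators in Lemma~\ref{l:lift} have uniformly bounded sparse norms.

\smallskip
\emph{The case $q>2$.} Take $k=\sum_{j=1}^Nk_{l_j-1}$. By \eqref{e:mainterm} and \eqref{e:errorterm}, $\la k*u_j,\rho\ra\ge\frac12-C2^{-D/q}$. Fix $D$ so that this is at least $\frac14$. The nonzero values of $|u_j|$ grow geometrically in $j$, so $|u|\lesssim\max_j|u_j|$ and $\|u\|_p\lesssim N^{1/p}$.

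Use Lemma~\ref{l:lift} with $H=1$, $f=u\otimes F$ and $g=(\rho\one_{[0,2^n)})\otimes G$. Then $\la T_mf,g\ra\gtrsim N$. Since $|g|\le1$ and $p_1\le p$, inequality \eqref{e:large} bounds the sparse forms by a multiple of
\[
\|f\|_p+\int_{-1}^2\M_pf\lesssim\|f\|_p\lesssim N^{1/p}.
\]
Here we used $p>1$. This is a contradiction for large $N$.

\smallskip
\emph{The case $q=2$.} Now $p_1=p=1$. Take $N=2^D$ with $D$ large, and $k=\sum_{l<n}k_l$. Let $d_j(x)\in[0,N)$ be the integer formed by the binary digits of $x$ in positions $l_{j-1},\dots,l_j-1$. The variables $d_1,\dots,d_N$ are independent and uniformly distributed on $[0,N)$ as $x$ ranges over $[0,2^n)$. Let $E$ be the set where no $d_j$ equals $0$ or $N-1$. On $E$, \eqref{e:mainterm} and \eqref{e:errorterm} give
\begin{equation}\label{e:Y}
\rho\cdot(k*u)=\sum_{j=1}^NY_j+\mathcal E,\qquad Y_j=\sum_{s=1}^{D-1}2^{D-s}\one\{d_j<2^s\},\qquad\|\mathcal E\|_2\lesssim N .
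\end{equation}
The set $E\cap\{d_j<2^s\}$ has measure $(2^s-1)2^{-D}(1-2/N)^{N-1}\gtrsim2^{s-D}$. Therefore $\la k*u,\rho\one_E\ra\gtrsim ND$.

Use Lemma~\ref{l:lift} with $H=n$, $f=u\otimes F$ and $g=(\rho\one_E)\otimes G$. Then
\[
\la T_mf,g\ra\gtrsim ND\sqrt n .
\]
Points of $E$ are at distance at least $2^{l_{j-1}}\ge2$ from $2^{l_j}\mathbb Z$. Consider an interval of $\nu$ integers that meets $E$. The mean of $|u_j|$ over it is $0$ if $\nu\le2^{l_{j-1}}$, is at most $2$ if $\nu\ge2^{l_j}$, and is at most $N$ otherwise. The last case occurs for at most one $j$, so the mean of $|u|$ is at most $3N$.

It follows that $\la f\ra_I\lesssim N$ for every interval $I$ that meets the support of $g$. (If $|I|<2^{-n}$, then $f$ vanishes on $I$.) Since $\log\|f\|_\infty\lesssim n$, the second bound in \eqref{e:orlicz} gives $\la f\ra_{I,X_1}\lesssim N\sqrt n$. The intervals of a sparse collection that are shorter than $1/4$ and meet $[0,1]$ have total length $O(1)$. Together with \eqref{e:large}, this bounds all sparse forms by $O(N\sqrt n)$. Letting $D\to\infty$ gives a contradiction, and completes the proof of Theorem~\ref{t:main}.

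\begin{remark}\label{r:TW}
In \eqref{e:Y} the $Y_j$ are independent, with mean $D-1$ and second moment $O(N)$. So the $L^1$ and $L^2$ norms of $\one_E(k*u)$ are both comparable to $ND$. In the Fourier setting, those of $\theta*F$ are both comparable to $\sqrt n$. By the Paley-Zygmund inequality, $|T_mf|\gtrsim ND\sqrt n$ on a subset of $[0,1]$ of measure $\gtrsim1$, whereas $\la f\ra_{[0,1],X_1}\lesssim N\sqrt n$. Thus the unit ball of $V_2$ is not bounded from $L(\log L)^{1/2}([0,1])$ to $L^{1,\infty}([0,1])$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCD} O. Bakas, V. Ciccone, F. Di Plinio, M. Fraccaroli, I. Parissis and M. Vitturi, \emph{Singular multipliers on multiscale Zygmund sets}, arXiv:2406.17521.

\bibitem{BCL} K. Ball, E. Carlen and E. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. \textbf{115} (1994).

\bibitem{BRS} D. Beltran, J. Roos and A. Seeger, \emph{Endpoint sparse domination for classes of multiplier transformations}, arXiv:2212.12437.

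\bibitem{CCDLO} W. Chen, A. Culiuc, F. Di Plinio, M. Lacey and Y. Ou, \emph{Endpoint sparse bounds for Walsh-Fourier multipliers of Marcinkiewicz type}, arXiv:1805.06060.

\bibitem{CR} R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. \textbf{79} (1980).

\bibitem{CRS} R. Coifman, J. L. Rubio de Francia and S. Semmes, \emph{Multiplicateurs de Fourier de $L^p(\mathbb R)$ et estimations quadratiques}, C. R. Acad. Sci. Paris S\'er. I \textbf{306} (1988).

\bibitem{CMP} D. Cruz-Uribe, J. M. Martell and C. P\'erez, \emph{Sharp weighted estimates for classical operators}, Adv. Math. \textbf{229} (2012).

\bibitem{HP} T. Hyt\"onen and C. P\'erez, \emph{Sharp weighted bounds involving $A_\infty$}, Anal. PDE \textbf{6} (2013).

\bibitem{Kel} C. N. Kellogg, \emph{An extension of the Hausdorff-Young theorem}, Michigan Math. J. \textbf{18} (1971).

\bibitem{Krol} S. Kr\'ol, \emph{Marcinkiewicz-type multiplier theorems and Littlewood-Paley inequalities for partitions with prescribed interval lengths}, arXiv:2612.16886.

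\bibitem{Ler} A. K. Lerner, \emph{Quantitative weighted estimates for the Littlewood-Paley square function and Marcinkiewicz multipliers}, Math. Res. Lett. \textbf{26} (2019); arXiv:1803.06981.

\bibitem{LPR} T. Luque, C. P\'erez and E. Rela, \emph{Optimal exponents in weighted estimates without examples}, arXiv:1307.5642.

\bibitem{NOT} F. Nazarov, R. Oberlin and C. Thiele, \emph{A Calder\'on-Zygmund decomposition for multiple frequencies and an application to an extension of a lemma of Bourgain}, Math. Res. Lett. \textbf{17} (2010).

\bibitem{Rud} W. Rudin, \emph{Some theorems on Fourier coefficients}, Proc. Amer. Math. Soc. \textbf{10} (1959).

\bibitem{TW} T. Tao and J. Wright, \emph{Endpoint multiplier theorems of Marcinkiewicz type}, Rev. Mat. Iberoamericana \textbf{17} (2001); arXiv:math/0001050.

\bibitem{Zyg} A. Zygmund, \emph{Trigonometric Series}, Cambridge University Press.

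\end{thebibliography}

\end{document}
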